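# Eventual periodicity and the radiation condition for the nonlinear KdV wavemaker problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the undamped Korteweg–de Vries equation on the half-line, started from rest and driven by small, asymptotically periodic Dirichlet data. For every forcing frequency outside an explicit countable set, we prove that the solution converges at rate $t^{-3/2}$ to a time-periodic solution, locally uniformly in space. The unknown boundary values converge at the same rate, and the solution stays uniformly small for all time. The limit obeys a nonlinear radiation condition: its far field is a finite-gap wave whose gaps can open only at wavenumbers of positive group velocity.

## 1. Introduction

A wavemaker at the end of an initially quiescent channel is modelled by
$$u_t+u_x+6uu_x+u_{xxx}=0\quad(x,t>0),\qquad u(x,0)=0,\qquad u(0,t)=g(t).\tag{1.1}$$
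In the experiments of Bona, Pritchard and Scott [BPS], periodic forcing produced a motion that became time-periodic at every point of the channel. The *eventual periodicity problem* is to prove this for (1.1). A closely related problem is to show that the unknown boundary values
$$g_1(t)=u_x(0,t),\qquad g_2(t)=u_{xx}(0,t)$$
become periodic. An inverse scattering analysis of (1.1) needs this information as input.

### Previous results

- For the linearized equation, eventual periodicity is proved in [SWY, BW], and with the rate $t^{-3/2}$ in [BL]. Mao, Mantzavinos and Hoefer [MMH] showed that the limit is selected by a radiation condition. They list the nonlinear problem as open.
- For the nonlinear equation with small data, it is known when a damping term is added [BSZ2], and on a bounded interval, where the boundary conditions dissipate energy [UZ].
- For (1.1) itself, the best result I know is that of Bona and Lenells [BL]. For $g=\epsilon\sin\omega t$, they showed that the coefficients of $\epsilon$ and $\epsilon^2$ in $g_1,g_2$ become periodic. The remainder is not controlled uniformly in time, so this does not decide the question for any fixed $\epsilon\neq0$.
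- For the driven Toda lattice, Deift, Kriecherbauer and Venakides [DKV] constructed periodic states that match the numerically observed limit, without proving convergence. The 2026 survey [AK] describes the analogous question for the nonlinear Schrödinger equation as open.

### New results

Let $\omega_c=2/(3\sqrt3)$ be the critical frequency of the dispersion relation $k-k^3$. Fix $\omega>0$ with
$$\omega_c\notin\omega\mathbb Z,\tag{1.2}$$
and put $T=2\pi/\omega$ and $\langle t\rangle=1+t$. Let $g$ and $G=\sum \hat G_ne^{in\omega t}$ be real $C^2$ functions with
$$g(0)=0,\qquad \|G\|_{C^2}\le\epsilon,\qquad |\partial_t^j(g-G)(t)|\le\epsilon\langle t\rangle^{-3/2}\quad(j=0,1,2).\tag{1.3}$$
An example is $g=G=a\sin\omega t$ with $a$ small.

By [BSZ1], problem (1.1) with $g\in H^{4/3}_{\rm loc}$ and $g(0)=0$ has a unique global solution $u\in C([0,\infty);H^3(\mathbb R_+))$, depending analytically on $g$. In particular, for small $\epsilon$,
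$$|g_1(t)|+|g_2(t)|\le C\epsilon\qquad(0\le t\le1).\tag{1.4}$$

**Theorem 1 (eventual periodicity).** *Assume (1.2). There are $\epsilon_0,C>0$, depending only on $\omega$, such that (1.3) with $\epsilon\le\epsilon_0$ implies the following.*

*(a) There are continuous $T$-periodic functions $G_1,G_2$, depending only on $G$, with*
$$|g_1(t)-G_1(t)|+|g_2(t)-G_2(t)|\le C\epsilon\langle t\rangle^{-3/2}.$$

*(b) $|u(x,t)|\le C\epsilon^{1/2}$ for all $x,t\ge0$.*

*(c) The KdV equation has a bounded continuous distributional solution $U$ on $x\ge0$, which is $T$-periodic in $t$, depends only on $G$, and satisfies $U(0,t)=G(t)$ and*
$$\max_{0\le x\le X}|u(x,t)-U(x,t)|\le C_X\,\epsilon\,\langle t\rangle^{-3/2}\qquad\text{for every }X>0.$$
*If $G\in C^\infty$, then $U\in C^\infty$ and $\partial_x^jU(0,t)=G_j(t)$ for $j=1,2$.*

Let $k_n$ be the root of $k-k^3=-n\omega$ selected by the linear radiation condition of [MMH]: either $k_n$ is real with group velocity $1-3k_n^2>0$, or $\operatorname{Im}k_n>0$. The first case occurs exactly when $|n|\le N:=\lfloor\omega_c/\omega\rfloor$.

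**Theorem 2 (nonlinear radiation condition).** *Under the same hypotheses:*

*(a) The asymptotic Dirichlet-to-Neumann map $G\mapsto(G_1,G_2)$ is real-analytic near $0$ from $C^2$ to $C^0\times C^0$, and*
$$G_j=\sum_n(ik_n)^j\hat G_ne^{in\omega t}+O(\epsilon^2).$$

*(b) There is a set*
$$E=[E_0,\infty)\setminus\bigcup_{n=1}^N(E_n^-,E_n^+),\qquad E_0=O(\epsilon),\quad E_n^\pm=k_n^2/4+O(\epsilon^{1/2}),$$
*with possibly empty gaps, which has the following property. For each $t$, every weak-$*$ limit point of $-U(x+\cdot\,,t)$ as $x\to\infty$ is a finite-gap potential for $E$. That is, its Schrödinger operator has spectrum $E$ and is reflectionless on $E$.*

*(c) The mass, as an improper integral, satisfies $\int_0^\infty u\,dx=\mathcal Ft+(T\text{-periodic})+O(\epsilon t^{-1/2})$, where*
$$\mathcal F=\hat G_0+\sum_n\min\big(3,|k_n|^{-2}\big)\,|\hat G_n|^2+O(\epsilon^3).$$

Thus the far field has at most $N$ phases, one for each outgoing harmonic. The infinitely many incoming wavenumbers with frequency in $\omega\mathbb Z$ open no gap. Part (c) establishes, for the true solution, the mass drift found at second order in [BL].

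I make no claim for large amplitudes, for nonzero initial data, or for the resonant frequencies $\omega=\omega_c/n$.

### Method

The Weyl function of $-\partial_x^2-u(\cdot,t)$ obeys a Riccati equation in $t$ whose coefficients are the boundary values; see for example [Sa]. Its analyticity in the spectral parameter determines $g_1,g_2$. This is the idea of the global relation [TF, L].

The new step is to exploit this uniformly in time. We work in a sector whose boundary passes exactly through the two critical points of the Floquet exponent of the *nonlinear* periodic state. The Riccati flow is damped on the rest of that boundary. A parity cancellation at the two critical points then gives a Volterra inequality with a small integrable kernel.

**Conventions.** Constants $C,c>0$ depend only on $\omega$ unless stated otherwise, and $\epsilon$ is always sufficiently small. The symbol $*$ denotes convolution on $[0,t]$. We put
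$$\theta(z)=z^3+z,\qquad \kappa(t)=\min(t^{-8/9},t^{-3/2}).$$
Then $\kappa\in L^1(0,\infty)$, $\langle t\rangle^{-3/2}\le\kappa$, and $\kappa*\kappa\le C\kappa$.

## 2. The Riccati equation

In this section $t$ lies in a fixed interval $[0,t_1]$, and constants may depend on $t_1$ and $u$.

For $\operatorname{Re}z>0$, the operator $(z-\partial_x)^{-1}f=\int_0^\infty e^{-z\tau}f(\cdot+\tau)\,d\tau$ has norm at most $1/\operatorname{Re}z$ on $H^k(\mathbb R_+)$ and on $L^\infty$. So for large $\operatorname{Re}z$, the equation
$$v=(z-\partial_x)^{-1}(u+v^2),\qquad\text{that is,}\qquad u=zv-v_x-v^2,\tag{2.1}$$
has a unique small solution, with $\|v\|_{H^3}\le C/\operatorname{Re}z$. The equation shows that $v\in C_tH^4$. The operator $z-\partial_x-2v:H^1\to L^2$ is invertible and $u\in C^1_tL^2$, so also $v\in C^1_tH^1$.

Gardner's identity [MGK] reads
$$u_t+u_x+6uu_x+u_{xxx}=(z-\partial_x-2v)\big[v_t+v_x+6(zv-v^2)v_x+v_{xxx}\big].$$
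Hence the bracket vanishes in $H^1$. Evaluate it at $x=0$ and eliminate the $x$-derivatives of $v$ by (2.1). The trace $w(z,t)=v|_{x=0}$ satisfies
$$w_t=-(1+z^2+2g)(zw-w^2-g)+(z-2w)g_1+g_2,\qquad w(z,0)=0.\tag{2.2}$$

We use two other forms of (2.2). For $m=w-z/2$,
$$m_t=(1+z^2+2g)(m^2+g-z^2/4)-2g_1m+g_2 .\tag{2.3}$$
This equation is even in $z$. For $y=w-g/z$ and $p=(p_1,p_2)=(g_1,\,g_2+g^2)$,
$$y_t+\theta y=zp_1+p_2-g'/z+\mathcal N(g,p_1,y),\qquad y(z,0)=0,\tag{2.4}$$
where
$$\mathcal N(g,p_1,y)=z^2y^2+(1+2g)(g/z+y)^2-2p_1(g/z+y).$$

Put $\alpha=1+z^2+2g$ and $\beta=zg+g_1$. Then $w=\phi_1/\phi_2$, where
$$\partial_t\phi_1=-(\theta+\beta)\phi_1+(\alpha g+zg_1+g_2)\phi_2,\qquad \partial_t\phi_2=-\alpha\phi_1+\beta\phi_2,$$
with initial value $(0,1)$. The $\phi_j$ are entire in $z$ and bounded by $e^{C(1+|z|^3)}$. This extends $w$ meromorphically to $\mathbb C$. As long as the solution of (2.2) stays finite,
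$$\phi_2=\exp\int_0^t\big(p_1-z^2y-(1+2g)w\big)\,ds\ne0.\tag{2.5}$$

The function $\psi=\exp\int_0^x(v-z/2)$ is a decaying solution of $-\psi''-u\psi=\lambda\psi$ with $\lambda=-z^2/4$. So $m$ is the Weyl function of $-\partial_x^2-u(\cdot,t)$, first for large $\operatorname{Re}z$ and then, by continuation, for $\operatorname{Re}z>0$.

**Lemma 3.** *For large $|z|$ with $|\arg z|\le2\pi/3$, we have $\phi_2\neq0$ and $y=O(z^{-2})$, uniformly for $t\le t_1$.*

*Proof.* For $|\arg z|\le5\pi/12$, iterating $v=(u+v_x+v^2)/z$ gives $v=u/z+u_x/z^2+O(z^{-3})$ in $H^1$. Hence $z^2y\to p_1$ uniformly in $t$.

On the rays $\arg z=\pm2\pi/3$ we have $z^3=|z|^3$. For large $|z|$, (2.4) gives
$$\partial_t|y|\le-\tfrac12|z|^3|y|+C|z|+C|z|^2|y|^2.$$
So $y=O(z^{-2})$ by continuity in $t$. Duhamel's formula then gives
$$z^2y=\int_0^tz^3e^{-\theta(t-s)}p_1(s)\,ds+O(1/z)\to p_1(t).$$
The convergence is uniform because $p_1$ is continuous and $p_1(0)=0$.

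By (2.5), in that sector and on those rays, $\phi_2\to1$ and the entire function $z^2\phi_1-zg\phi_2=z^2y\phi_2$ is bounded. The two remaining sectors have opening $\pi/4<\pi/3$. The Phragmén–Lindelöf theorem extends both statements to them, uniformly in $t$. ∎

## 3. The sector and a linear inversion formula

For $1/2\le b\le 2/3$ put
$$\Sigma_b=\{z:|\arg(z-b/\sqrt3)|\le2\pi/3\},\qquad\Gamma_b=\partial\Sigma_b,\qquad\theta_b(z)=z^3+3b^2z,$$
with $\Gamma_b$ positively oriented. These sectors decrease with $b$ and stay away from $0$. For $b_c=1/\sqrt3$ we have $\theta_{b_c}=\theta$.

The upper half of $\Gamma_b$ is $z=ib+re^{2\pi i/3}$ with $r\ge-2b/\sqrt3$, and the lower half is its conjugate. On the upper half,
$$\theta_b=2ib^3+3b\,e^{-i\pi/6}r^2+r^3,\qquad \operatorname{Re}\theta_b=r^2\big(\tfrac{3\sqrt3}2b+r\big)\ge c\,r^2(1+|r|).\tag{3.1}$$

Let $\operatorname{Re}s\ge0$ and $s\ne\pm2ib^3$. By (3.1), $\theta_b+s$ has no zero on $\Gamma_b$. Counting for large $s>0$, it has exactly two zeros $z_1(s),z_2(s)$ in $\Sigma_b$. They are distinct, because double zeros occur only at $\pm ib$.

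The third zero $z_0(s)$ lies outside $\Sigma_b$. It has $\operatorname{Re}z_0\le0$, because no zero is purely imaginary when $\operatorname{Re}s>0$. The imaginary axis leaves $\Sigma_b$ exactly along $(-ib,ib)$. Therefore, for $b=b_c$,
$$z_0(in\omega)=ik_n.\tag{3.2}$$

We shall use the vector test function
$$\varphi_b(z)=\theta_b'(z)\,(z^{-7/3},z^{-8/3})^{\mathsf T}.$$
It is holomorphic on $\Sigma_b$, vanishes at $\pm ib$, and is $O(|z|^{-1/3})$.

**Lemma 4.** *For $q=(q_1,q_2)$ continuous on $[0,t_1]$, put*
$$d^0(z,t)=\int_0^te^{-\theta_b(z)(t-s)}\big(zq_1(s)+q_2(s)\big)\,ds,\qquad I(t)=\frac1{2\pi i}\int_{\Gamma_b}\varphi_b\,d^0\,dz.$$
*If $I$ is absolutely continuous, then $|q|\le C\,\kappa*|I+I'|$ almost everywhere, with an absolute constant $C$.*

*Proof.* Extend $q$ by zero. By (3.1), $d^0=O(z^{-2})$ on $\Gamma_b$. Taking Laplace transforms and computing residues gives $\hat I(s)=\mathcal M(s)\hat q(s)$ for $\operatorname{Re}s>0$, where
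$$\mathcal M=\begin{pmatrix}z_1^{-7/3}&z_2^{-7/3}\\ z_1^{-8/3}&z_2^{-8/3}\end{pmatrix}\begin{pmatrix}z_1&1\\ z_2&1\end{pmatrix}.$$

The roots $z_1,z_2$ continue analytically to the plane cut along the two half-lines $\pm2ib^3-[0,\infty)$. They remain distinct, including on both sides of the cuts. This also holds at the tips: the simple zero there is $\pm2ib$, which is interior to $\Sigma_b$ and so is one of $z_1,z_2$. Neither root vanishes, since $0$ is a root only for $s=0$, where it equals $z_0$.

Hence $z_1^{1/3},z_2^{1/3}$ also continue and remain distinct, and $\mathcal M^{-1}$ is holomorphic on the cut plane. Near each tip $s_0$ it is holomorphic in $(s-s_0)^{1/2}$. At infinity,
$$|z_l|\asymp|z_1-z_2|\asymp|s|^{1/3},\qquad|z_1^{1/3}-z_2^{1/3}|\asymp|s|^{1/9},$$
so $\mathcal M^{-1}=O(|s|^{8/9})$.

It follows that $(1+s)^{-1}\mathcal M(s)^{-1}$ is the Laplace transform of a function $R$. Collapsing the inversion contour onto the cuts gives
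$$R(t)=e^{-t}\mathcal M(-1)^{-1}+\sum_\pm e^{\pm2ib^3t}\int_0^\infty e^{-\tau t}j_\pm(\tau)\,d\tau,$$
where the jumps satisfy $|j_\pm(\tau)|\le C\min(\tau^{1/2},\tau^{-1/9})$. Thus $|R|\le C\kappa$, uniformly in $b$.

Finally, $R*I=e^{-t}*q$ and $I(0)=0$. Applying $1+\partial_t$ gives $q=R*(I+I')$. ∎

## 4. The periodic state

By (3.1) and (1.2), $\operatorname{dist}(\theta(z),i\omega\mathbb Z)\ge c|z|^3$ on $\Gamma_{b_c}$. This persists under small translations of the contour. Fix $b'<b_c$ such that it holds on $\Gamma_b$ for all $b\in[b',b_c]$, and put $\Sigma'=\Sigma_{b'}$. Then the zeros of $\theta+in\omega$ in $\Sigma'$ are exactly $z_1(in\omega)$ and $z_2(in\omega)$.

Let $\mathcal A$ be the Wiener algebra of real $T$-periodic functions. Let $\mathcal A_j$ consist of the series $Y=\sum Y_n(z)e^{in\omega t}$ with $Y_n$ continuous on $\Sigma'$ and holomorphic inside, such that
$$Y(\bar z,t)=\overline{Y(z,t)},\qquad\|Y\|_j=\sum_n\sup_{\Sigma'}|z^jY_n|<\infty.$$
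Then $\mathcal A_j\mathcal A_k\subset\mathcal A_{j+k}$ and $\mathcal A_{j+1}\subset\mathcal A_j$. By (1.3), $G$ and $G'$ are $O(\epsilon)$ in $\mathcal A$.

**Proposition 5.** *The equation*
$$Y_t+\theta Y=zP_1+P_2-G'/z+\mathcal N(G,P_1,Y)\tag{4.1}$$
*has a unique small solution $(P,Y)\in\mathcal A^2\times\mathcal A_2$. It has norm $O(\epsilon)$ and depends analytically on $G$.*

*Proof.* First consider $Y_t+\theta Y=zP_1+P_2+F$ with $F\in\mathcal A_1$. Mode by mode,
$$Y_n=\frac{zP_{1,n}+P_{2,n}+F_n(z)}{\theta(z)+in\omega}.$$
This is holomorphic in $\Sigma'$ exactly when the numerator vanishes at $z_1$ and $z_2$. These two conditions determine $P_{1,n},P_{2,n}$. Since $|z_1-z_2|\ge c(|z_1|+|z_2|)$ uniformly in $n$, we get
$$|P_{1,n}|+|P_{2,n}|\le C\sup|zF_n|.$$
Hence $|z^2Y_n|\le C\sup|zF_n|$ on $\partial\Sigma'$. The same bound holds in $\Sigma'$ by the maximum principle for bounded functions. The reality conditions follow from uniqueness.

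So $F\mapsto(P,Y)$ is bounded from $\mathcal A_1$ to $\mathcal A^2\times\mathcal A_2$. The map $\mathcal N$ is a continuous polynomial with values in $\mathcal A_1$, with no constant or linear terms. The analytic implicit function theorem finishes the proof. ∎

Define $G_1=P_1$, $G_2=P_2-G^2$ and $W=G/z+Y$. Then $W$ is a periodic solution of the differential equation (2.2) with coefficients $(G,G_1,G_2)$.

**The Floquet exponent.** Fix $r_1\le1/50$ such that the disc $\mathbb D=\{|z-ib_c|\le4r_1\}$ lies inside $\Sigma'$. Then so does $-\mathbb D$. Since (2.3) is even in $z$, its periodic version has the two solutions
$$M_\pm(z,t)=\mp z/2+W(\pm z,t),\qquad z\in\mathbb D.$$
Put
$$\vartheta=(1+z^2+2G)(M_--M_+)=\theta+O(\epsilon),\qquad\Theta(z)=\frac1T\int_0^T\vartheta(z,t)\,dt.$$

For imaginary $z$ we have $M_-=\overline{M_+}$, so $\Theta$ is imaginary. Thus $k\mapsto\Theta(ik)/i$ is a real analytic $O(\epsilon)$ perturbation of $k-k^3$. It has a real critical point $b_*=b_c+O(\epsilon)$.

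Write $\Sigma_*,\Gamma_*,\theta_*,\varphi_*$ for the objects of §3 with $b=b_*$. Then $\Sigma_*\subset\Sigma'$. The function $\Theta-\theta_*$ is imaginary and stationary at $ib_*$, and its second derivative is $O(\epsilon)$. Regard functions on $\Gamma_*$ as functions of the parameter $r$. Then (3.1) gives
$$\operatorname{Re}\Theta(r)\ge r^2,\qquad|\Theta(r)-\Theta(-r)|\le C|r|^3\qquad(|r|\le r_1).\tag{4.2}$$

## 5. The main estimate

Put $h=g-G$, $q=p-P$ and $d=y-Y$. Subtracting (4.1) from (2.4) gives
$$d_t+\theta_*d=zq_1+q_2+F,\tag{5.1}$$
where
$$F=(\theta_*-\theta)d-h'/z+\mathcal N(g,p_1,Y+d)-\mathcal N(G,P_1,Y).$$

**Proposition 6.** *For all $t\ge0$, the function $y(\cdot,t)$ is holomorphic on $\Sigma_*$, and*
$$|q(t)|\le C\epsilon\langle t\rangle^{-3/2},\tag{5.2}$$
$$|y(z,t)|\le C\epsilon|z|^{-2}\qquad(z\in\Sigma_*),\tag{5.3}$$
$$|d(z,t)|\le C\epsilon|z|^{-3/2}\langle t\rangle^{-3/2}\qquad(\operatorname{Re}z\ge1).\tag{5.4}$$

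Theorem 1(a) follows at once from (5.2).

*Proof.* Put $\eta=\epsilon^{1/2}$. Suppose that, for some $t_1\ge1$,
$$|q(t)|\le\eta\langle t\rangle^{-3/2}\quad\text{on }[0,t_1].\tag{5.5}$$
By (1.4) this holds for $t_1=1$. We shall deduce (5.2) on $[0,t_1]$ with a constant independent of $t_1$. Since $q$ is continuous, (5.2) then holds for all $t$.

Put $f=|q|+\epsilon\langle t\rangle^{-3/2}$, so that $\int_0^{t_1}f\le4\eta$. Let $d^0$ be as in Lemma 4 with $b=b_*$, and put $d^1=d-d^0$.

Let $r_0\le r_1$ be a small number, to be chosen. Split $\Gamma_*$ into the *near part*, made of the two segments $|r|\le r_0$ about $\pm ib_*$, and the remaining *far part*. Constants $C',c'$ may depend on $r_0$, but $C$ may not. By conjugation symmetry, pointwise estimates are needed only on the upper half.

**Step 1. The near part.** The variable $\rho=(m-M_+)/(m-M_-)$ linearizes the periodic Riccati equation. Indeed, (2.3) gives
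$$\rho_t=-\vartheta\rho+\frac{M_+-M_-}{(m-M_-)^2}\,Q.\tag{5.6}$$
Here $Q$ is the difference between the right sides of (2.3) with coefficients $(g,g_1,g_2)$ and $(G,G_1,G_2)$. It is a polynomial in $(z,m)$, quadratic in $m$, with coefficients $O(f(t))$.

Put $\sigma=\rho\exp\int_0^t(\vartheta-\Theta)\,ds$. The exponential factor is periodic and equals $1+O(\epsilon)$. Since $m-M_-=(M_+-M_-)/(1-\rho)$ and $|M_+-M_-|\asymp1$, we obtain
$$\sigma_t=-\Theta(z)\sigma+S(z,\sigma,t),\qquad|S|\le Cf(t),$$
with $S$ holomorphic on $\mathbb D\times\{|\sigma|\le1/2\}$. The initial value of $\sigma$ is holomorphic and $O(\epsilon)$ on $\mathbb D$.

Write
$$B_a(r,t)=\epsilon e^{-ar^2t}+\int_0^te^{-ar^2(t-s)}f(s)\,ds.$$
By (4.2), on the near part,
$$|\sigma|\le CB_1\le C\eta.$$
In particular $|\sigma|$ never reaches $1/4$, and $w$ stays finite.

Next consider $\sigma_o=\sigma(r)-\sigma(-r)$. By (4.2) and Cauchy's estimates for $S$,
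$$|\partial_t\sigma_o+\Theta(r)\sigma_o|\le C|r|^3B_1+Cf\,(|r|+|\sigma_o|),\qquad|\sigma_o|_{t=0}\le C\epsilon|r|.$$
Apply Gronwall's inequality, using $\int f\le1$ and $r^2te^{-r^2t}\le Ce^{-r^2t/2}$. This gives
$$|\sigma_o|\le C|r|B_{1/2}.$$

Now $d=(M_+-M_-)\rho/(1-\rho)-h/z$. By (5.1), both $d$ and $d_t$ are therefore holomorphic functions of $(z,\sigma)\in\mathbb D\times\{|\sigma|\le1/2\}$, bounded by $C(|\sigma|+f)$. Cauchy's estimates give, for $\Phi=d$ and $\Phi=d_t$,
$$|\Phi(r)|+|r|^{-1}|\Phi(r)-\Phi(-r)|\le C(B_{1/2}+f).\tag{5.7}$$
The same argument gives (5.7) for $d^0$ and $d^0_t$, with $\theta_*$ in place of $\Theta$ and $zq_1+q_2$ in place of $S$. So (5.7) also holds for $d^1$ and $d^1_t$.

Let $\chi$ be holomorphic and bounded by $C$ on $\mathbb D\cup(-\mathbb D)$. Since $\theta_*'(\pm ib_*)=0$, the product $\theta_*'\chi$ is $O(r)$ and its even part is $O(r^2)$. Pairing $r$ with $-r$, we find for any $\Phi$ satisfying (5.7) that
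$$\Big|\int_{\rm near}\theta_*'\chi\,\Phi\,dz\Big|\le C\int_0^{r_0}r^2(B_{1/2}+f)\,dr\le C\big(\epsilon K_0+K_0*f+r_0f\big).\tag{5.8}$$
Here $K_0(t)=\int_0^{r_0}r^2e^{-r^2t/2}\,dr$. This kernel satisfies
$$K_0\le C\langle t\rangle^{-3/2},\qquad\|K_0\|_{L^1}=2r_0.$$

**Step 2. The far part.** Here $\operatorname{Re}\theta_*\ge2c'|z|^3$ by (3.1). Put $\mathcal E(t)=e^{-c'|z|^3t}$, and take $\epsilon$ small depending on $r_0$.

We have $|\theta-\theta_*|\le C\epsilon|z|$ and $|g|+|g'|+|p|\le C\eta$. So (2.4) gives
$$\partial_t|y|\le-c'|z|^3|y|+C\eta|z|+C|z|^2|y|^2.$$
By continuity in $t$, $y$ stays finite and $|y|\le C'\eta|z|^{-2}$. The formula for $\mathcal N$ now gives
$$|F|\le C'\eta|z||d|+C'|z|^{-1}\tilde f,\qquad\text{where }\tilde f=\eta|q|+\epsilon\langle t\rangle^{-3/2}\ge\eta f.$$
In (5.1), the first term of this bound is absorbed by the damping. Since $d(z,0)=-Y(z,0)$,
$$|d|\le C\epsilon|z|^{-2}\mathcal E+C'|z|\,\mathcal E*f.\tag{5.9}$$
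Consequently
$$|F|\le C'|z|^{-1}\big(\epsilon\mathcal E+\tilde f+|z|^3\,\mathcal E*\tilde f\big).$$

The function $d^1$ solves $d^1_t+\theta_*d^1=F$ with initial value $-Y(z,0)$. Using $|z|^3\,\mathcal E^2*\mathcal E\le\mathcal E/c'$, we obtain
$$|d^1|+|d^1_t|\le C'\big(\epsilon|z|\mathcal E+|z|^{-1}\tilde f+|z|^2\,\mathcal E*\tilde f\big).$$
Moreover $|\varphi_*|\le C|z|^{-1/3}$ and $\int_{\rm far}|z|^{5/3}\mathcal E\,|dz|\le C'\kappa$. Therefore
$$\int_{\rm far}|\varphi_*|\,(|d^1|+|d^1_t|)\,|dz|\le C'\epsilon\kappa+C'\eta\,\big(|q|+\kappa*|q|\big).\tag{5.10}$$

**Step 3. No poles enter the sector.** By Steps 1 and 2 and (2.5), $\phi_2$ has no zero on $\Gamma_*$ for $t\le t_1$. By Lemma 3 it has no large zero in $\Sigma_*$. Since $\phi_2\equiv1$ at $t=0$, the argument principle shows that it has no zero in $\Sigma_*$ for any $t\le t_1$.

So $d$ is holomorphic on $\Sigma_*$, and it is $O(z^{-2})$ there by Lemma 3. Hence $\int_{\Gamma_*}\varphi_*d\,dz=0$. The function $I$ of Lemma 4 is therefore
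$$I=-\frac1{2\pi i}\int_{\Gamma_*}\varphi_*\,d^1\,dz.$$

**Step 4. Closing the estimate.** By (5.7) and (5.10), $\varphi_*d^1_t$ is integrable on $\Gamma_*\times[0,t_1]$. So $I$ is absolutely continuous. Estimates (5.8) and (5.10) give
$$|I+I'|\le C'\epsilon\kappa+(Cr_0+C'\eta)|q|+(CK_0+C'\eta\kappa)*|q|.$$
Lemma 4 then yields
$$|q|\le C'\epsilon\kappa+K*|q|,\qquad K=(Cr_0+C'\eta)\kappa+C\kappa*K_0.\tag{5.11}$$
By continuity this holds at every $t\in(0,t_1]$.

We have $K\le C'\kappa$ and $\|K\|_{L^1}\le Cr_0+C'\eta$. Choose first $r_0$ and then $\epsilon_0$ so that $\|K\|_{L^1}\le1/6$. Integrating (5.11) gives $\|q\|_{L^1(0,t_1)}\le C'\epsilon$.

Let $L=\max_{[0,t_1]}\langle t\rangle^{3/2}|q|$. For $t\ge1$, splitting the convolution at $t/2$ gives
$$(K*|q|)(t)\le\|q\|_{L^1}\sup_{\tau\ge t/2}K(\tau)+\frac{2^{3/2}}6\,L\langle t\rangle^{-3/2}\le(C'\epsilon+L/2)\langle t\rangle^{-3/2}.$$
Together with (1.4) for $t\le1$, this gives $L\le C'\epsilon+L/2$. This proves (5.2). From now on $r_0$ is fixed.

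**Step 5. The remaining bounds.** We now have $f\le C\epsilon\langle t\rangle^{-3/2}$ for all $t$. By (5.7), $|d|\le C\epsilon$ on the near part. By (5.9), $|d|\le C\epsilon|z|^{-2}\langle t\rangle^{-3/2}$ on the far part. The maximum principle for the bounded function $z^2y$ gives (5.3).

For $\operatorname{Re}\zeta\ge1$, Cauchy's formula gives
$$\theta_*'(\zeta)\zeta^{-3/2}d(\zeta,t)=\frac1{2\pi i}\int_{\Gamma_*}\frac{\theta_*'(z)z^{-3/2}d(z,t)}{z-\zeta}\,dz.$$
Here $|z-\zeta|\ge c|\zeta|$ on $\Gamma_*$ and on $\pm\mathbb D$. On the near part use (5.8) with $\chi=\zeta z^{-3/2}/(z-\zeta)$, and on the far part use the pointwise bound. The right side is at most $C\epsilon|\zeta|^{-1}\langle t\rangle^{-3/2}$. Since $|\theta_*'(\zeta)|\ge c|\zeta|^2$, (5.4) follows. ∎

## 6. From the boundary to the interior

### Proof of Theorem 1(b)

Fix $t$. Put $V(x)=-u(x,t)$ for $x\ge0$ and $V(x)=-g(t)$ for $x<0$. With $\lambda=-z^2/4$, the right and left Weyl functions of $H=-\partial_x^2+V$ at $x=0$ are
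$$m_+=w-z/2,\qquad m_-=-\sqrt{z^2/4-g}.$$

We use the trace formula of Gesztesy and Simon [GS]. If $V$ is continuous and bounded below and $\lambda_0\le\inf\operatorname{spec}H$, then
$$V(x)=\lambda_0+\lim_{a\downarrow0}\int_{\lambda_0}^\infty e^{-a\lambda}\big(1-2\xi(x,\lambda)\big)\,d\lambda.\tag{6.1}$$
Here $\pi\xi\in[0,\pi]$ is the argument of $-1/(m_++m_-)$ at $\lambda+i0$, with the Weyl functions based at $x$.

Let $\varrho(a,b)=|a-b|/|a-\bar b|$ be the pseudo-hyperbolic metric on the upper half-plane. When $m_\pm$ are nonreal,
$$|1-2\xi|\le|\cos\pi\xi|\le\frac{|m_++\overline{m_-}|}{|m_++m_-|}=\varrho(m_+,-\overline{m_-});$$
compare [GHS]. The right side does not depend on $x$, because changing the base point applies the same real Möbius map to $m_+$ and $-\overline{m_-}$. So it suffices to estimate it at $x=0$.

*Negative energies.* For $|z|,|w|\le1$, equation (2.2) reads
$$w_t=-(1+z^2)(z-w)w+O(\epsilon).$$
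For real $z\in[C_1\epsilon^{1/2},1]$ with $C_1$ large, it preserves the interval $|w|\le z/4$. For $z\ge1$ the same bound follows from (5.3). Thus $m_\pm$ are finite and negative for $z\ge C_1\epsilon^{1/2}$, which excludes eigenvalues there. The essential spectrum is $[\min(0,-g),\infty)$. So we may take $\lambda_0=-C\epsilon$.

*High energies.* Put $z=-ik$, so that $\lambda=k^2/4$. For $k\ge1$, (5.3) shows that $m_+$ and $-\overline{m_-}$ both equal $ik/2+ig/k+O(\epsilon k^{-2})$. So $|1-2\xi|\le C\epsilon k^{-3}$, and this range contributes $O(\epsilon)$ to (6.1).

*The range $0<k\le1$.* Put $\delta=|1-e^{-\theta(-ik)T}|$, so that $\delta\le Ck$. By (1.2) the zeros of $1-e^{-\theta(-ik)T}$ are simple. So the set where $\delta<C_1\epsilon^{1/2}$ has measure $O(\epsilon^{1/2})$, and it contributes $O(\epsilon^{1/2})$.

Suppose instead that $\delta\ge C_1\epsilon^{1/2}$. The operator $(\partial_t+\theta)^{-1}$ has norm at most $T/\delta$ on continuous periodic functions. For $C_1$ large, the contraction principle gives a periodic solution $M$ of the periodic version of (2.3), with
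$$|M-ik/2|\le C\epsilon/\delta\le k/10.$$
The coefficients of (2.3) are now real. So $\overline M$ is another solution, and $m$ stays in the upper half-plane.

Apply (5.6) with $(M_+,M_-)=(M,\overline M)$. Then $\vartheta$ is imaginary and $|m-\overline M|\ge k/3$, so $\partial_t\varrho(m,M)\le Cf/k$. Since $\int_0^\infty f\le C\epsilon$ and $-\overline{m_-}=ik/2+O(\epsilon/k)$, we get
$$\varrho(m_+,-\overline{m_-})\le\frac{C\epsilon}{\delta k}\le\frac{C\epsilon^{1/2}}k.$$
Because $d\lambda=k\,dk/2$, this contributes $O(\epsilon^{1/2})$ too. Hence $|V|\le C\epsilon^{1/2}$. ∎

### Proof of Theorem 1(c)

We use Simon's $A$-function [Si]. For a continuous function $u$ on $[0,\infty)$ with $|u|\le1$, consider
$$A(x,\tau)=u(x+\tau)+\int_0^\tau\!\!\int_0^\beta A(x+\tau-\beta,\gamma)\,A(x+\tau-\beta,\beta-\gamma)\,d\gamma\,d\beta.\tag{6.2}$$
Solve this as a power series in $u$. The series is majorized by the case $u\equiv1$, which gives
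$$|A|\le\sum_{n\ge0}\frac{\tau^{2n}}{n!\,(n+1)!}\le e^{2\tau}.$$
The Laplace transform of $A(x,\cdot)$ is the small bounded solution of (2.1). So for $\operatorname{Re}z>2$, the Weyl function of $-\partial_x^2-u$ is
$$-z/2+\int_0^\infty e^{-z\tau}A(0,\tau)\,d\tau.$$

Let $\tilde u$ be a second such function, with solution $\tilde A$. Fix $X$, put $\ell=2+6X$, and set
$$D=\max_{[0,X]}e^{-\ell x}|u-\tilde u|,\qquad D'=\max_{x+\tau\le X}e^{-\ell(x+\tau)}|A-\tilde A|.$$
The two double integrals in (6.2) differ by at most
$$\frac{2X}{\ell-2}\,D'e^{\ell(x+\tau)}=\tfrac13D'e^{\ell(x+\tau)}.$$
So $D'\le\frac32D$. Hence the map $u\mapsto A(0,\cdot)-u$ is $\frac12$-Lipschitz in the weighted norm, and
$$\max_{[0,X]}|u-\tilde u|\le2e^{\ell X}\max_{[0,X]}|A(0,\cdot)-\tilde A(0,\cdot)|.\tag{6.3}$$

By part (b), we may apply this to $u(\cdot,t)$ and $u(\cdot,t')$, where $t'=t+nT$ and $n\ge1$. We have $w=W+h/z+d$ with $W$ periodic. Laplace inversion gives
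$$A(0,\tau)-\tilde A(0,\tau)=h(t)-h(t')+\frac1{2\pi i}\int_{\operatorname{Re}z=3}e^{z\tau}\big(d(z,t)-d(z,t')\big)\,dz.$$
By (5.4) and (6.3),
$$\max_{[0,X]}|u(\cdot,t)-u(\cdot,t+nT)|\le C_X\,\epsilon\langle t\rangle^{-3/2},$$
uniformly in $n$.

So $U(x,t)=\lim_nu(x,t+nT)$ exists locally uniformly, with the stated rate. It is bounded, continuous and periodic, has boundary value $G$, and solves KdV in distributions. Passing to the limit in (6.2) shows that its Weyl function is $W-z/2$. By (6.3), $U$ depends only on $G$.

Suppose now that $G\in C^\infty$. The analytic map of Proposition 5 commutes with time translations, so $P$ and $Y$ are smooth in $t$. Hence so is the $A$-function of $U$ at $x=0$, as an element of $C[0,X]$. The analytic map $u\mapsto A(0,\cdot)$ has invertible derivative, by the Lipschitz bound above. So $t\mapsto U(\cdot,t)\in C[0,X]$ is smooth.

Integrate (1.1) three times in $x$ and pass to the limit, using part (a):
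$$U=G+xG_1+\frac{x^2}2(G_2+G+3G^2)-\int_0^x\Big[(x-x')(U+3U^2)+\frac{(x-x')^2}2U_t\Big]dx'.$$
This gives smoothness in $x$ and the stated boundary values. ∎

## 7. Proof of Theorem 2

**(a)** Analyticity is part of Proposition 5. Let $z_0=ik_n$, which lies outside $\Sigma'$ by (3.2). We have
$$\theta(z)+in\omega=(z-z_0)(1+z^2+zz_0+z_0^2).$$
So the holomorphic periodic solution of the linearization of (2.2) has Fourier coefficients
$$W_n=\frac{\hat G_n}{z-z_0},\qquad G_{1,n}=z_0\hat G_n,\qquad G_{2,n}=z_0^2\hat G_n.\tag{7.1}$$
This identifies the linear term.

**(b)** The periodic version of (2.3) is the equation for $\Psi_2/\Psi_1$, where
$$\Psi_t=\begin{pmatrix}G_1&-\alpha\\ \alpha(G+\lambda)+G_2&-G_1\end{pmatrix}\Psi,\qquad\alpha=1-4\lambda+2G.$$
Let $\mathcal T(\lambda)$ be the monodromy matrix over $[t,t+T]$. It is entire, real for real $\lambda$, and has determinant one. The discriminant $\Delta=(\operatorname{tr}\mathcal T)^2-4$ does not depend on $t$. Comparison with $G=0$ shows that neither $\Delta$ nor $\mathcal T_{12}$ vanishes identically.

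The Weyl function $M=W-z/2$ of $-\partial_x^2-U(\cdot,t)$ is periodic in $t$. So, by analytic continuation to all $\operatorname{Im}\lambda>0$,
$$\mathcal T_{12}M^2+(\mathcal T_{11}-\mathcal T_{22})M-\mathcal T_{21}=0.$$
This quadratic has discriminant $\Delta$. Off a discrete set, $M$ therefore continues analytically across the real axis. It is real where $\Delta>0$ and nonreal where $\Delta<0$. Hence $E=\overline{\{\Delta<0\}}$ is both the essential spectrum and an essential support of the absolutely continuous spectrum.

We now locate $E$.

- For $\lambda\ge1/12$, the point $z=-2i\sqrt\lambda$ lies in $\Sigma'$, and $M=i\sqrt\lambda+O(\epsilon)$ is nonreal. So $[1/12,\infty)\subset E$.
- For $\lambda\le-1/16$, the point $z\ge1/2$ lies in $\Sigma'$, and $M$ is real and analytic. So these points are not in $E$.
- On a complex neighbourhood of $[-1/16,1/12]$,
$$\Delta=-4\sin^2\big(T(k-k^3)/2\big)+O(\epsilon),\qquad k=2\sqrt\lambda.$$

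On the last interval, by (1.2), the leading term has a simple zero at $0$, double zeros at $k_1^2/4,\dots,k_N^2/4$, and no others. Rouché's theorem gives the stated form of $E$.

Finally we use Remling's theorem [R, §4]. For a bounded half-line potential, every weak-$*$ limit point of its translates is reflectionless on the essential support of the absolutely continuous spectrum. The spectrum of that limit point is also contained in the original essential spectrum. This applies to $-U(\cdot,t)$ by Theorem 1. A potential that is reflectionless on $E$ has $E$ in its spectrum, so (b) follows.

**(c)** Integrate (1.1) over $[0,X]\times[0,t]$ and let $X\to\infty$:
$$\int_0^\infty u\,dx=\int_0^t(g+3g^2+g_2)\,ds.$$
By Theorem 1(a) this has the stated form, and $\mathcal F$ is the time average of $G+2G^2+P_2$.

Average (4.1) in time at $z=i$, where $\theta=0$. The average of $P_2$ equals the average of $-\operatorname{Re}\mathcal N$ at that point. Put $s_n=2\operatorname{Re}(ik_n)$ and $\nu_n=|k_n|^2$. By (7.1), pairing $n$ with $-n$, the average of $\mathcal N$ is
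$$\sum_n|\hat G_n|^2\,\frac{1-\nu_n+s_n^2-s_nz}{z^2-s_nz+\nu_n}+O(\epsilon^3).$$

If $k_n$ is real, then $s_n=0$ and $\nu_n<1/3$, and the fraction equals $-1$ at $z=i$. Otherwise $\operatorname{Re}\theta(ik_n)=0$ gives $s_n^2=3\nu_n-1>0$, and the real part of the fraction at $z=i$ is $2-1/\nu_n$. Adding the average of $G+2G^2$ gives the formula for $\mathcal F$. ∎
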